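\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\Nc}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Div}{\mathrm{Div}}
\DeclareMathOperator{\esc}{esc}
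\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Singular Vectors on Large Self-similar Sets]{The Exact Dimension of Singular Vectors on Large Self-similar Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Hausdorff dimension of the set of singular vectors on self-similar sets of small codimension. For each $d\geq2$ there is $\e_d>0$ such that this dimension equals $\dim_H\K-d/(d+1)$ whenever $\K\subset\R^d$ satisfies the open set condition, has dimension at least $d-\e_d$, and has a virtually abelian rotation group. The last condition always holds in the plane. This answers the question of Bugeaud, Cheung and Chevallier for squares of Cantor sets of large dimension, and the answer differs from the one conjectured by Khalil. We also find the dimension of the set of points of $\K$ whose diagonal orbit in the space of lattices loses a prescribed proportion of its mass. The main tool is a transversality estimate, with a uniform power saving, between self-similar measures and random compositions of projective maps.
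\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
This article computes the dimension of the singular vectors lying on a fractal. Throughout, $d\geq 2$. A vector $x\in\R^d$ is \textbf{singular} if, for every $c>0$ and all large $N$, some integer $1\leq q\leq N$ satisfies $\dist(qx,\Z^d)\leq cN^{-1/d}$. We write $\Sing(d)$ for the set of these vectors. By the work of Cheung \cite{Ch} and of Cheung and Chevallier \cite{CC},
\[ \dim_H\Sing(d)=d-\frac d{d+1}. \]
Bugeaud, Cheung and Chevallier \cite[Problem 6]{BCC} asked the following for the square of the middle thirds Cantor set.

\begin{question}\label{q:BCC}
Given a self-similar set $\K\subset\R^d$, what is $\dim_H(\Sing(d)\cap\K)$?
\end{question}

Khalil \cite{Kh} gave an upper bound under the open set condition. With $s=\dim_H\K$, his bound is never smaller than $sd/(d+1)$, and it takes this value in his main examples. He conjectured that it is sharp when rational vectors are dense in $\K$. The known lower bounds are much smaller. Apart from degenerate cases, we know of no fractal for which Question \ref{q:BCC} has been answered.

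Let $\K$ be the limit set of an iterated function system (IFS) of finitely many contracting similarities $f_i=\rho_iO_i+b_i$, with $O_i\in\mathrm O(d)$. Its \textbf{rotation group} is the group generated by the $O_i$. This group is virtually abelian if $d=2$, if the IFS is homogeneous, or if the $f_i$ are homotheties.

\begin{thmA}\label{thm:A}
There is $\e_d>0$, depending only on $d$, with the following property. Let $\K\subset\R^d$ be the limit set of an IFS of similarities which satisfies the open set condition and has a virtually abelian rotation group. If $s=\dim_H\K\geq d-\e_d$, then
\[ \dim_H\big(\Sing(d)\cap\K\big)=s-\frac d{d+1}. \]
\end{thmA}

No arithmetic assumption is made on the IFS, and $\e_d$ does not depend on the number of maps or on their contraction ratios.

\begin{corollary}
Every self-similar set $\K\subset\R^2$ with the open set condition and $\dim_H\K\geq2-\e_2$ satisfies $\dim_H(\Sing(2)\cap\K)=\dim_H\K-2/3$. In particular, if $b$ is large and $\mathcal C\subset[0,1]$ is the Cantor set obtained by omitting one digit in base $b$, then
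\[ \dim_H\big(\Sing(2)\cap(\mathcal C\times\mathcal C)\big)=\frac{2\log(b-1)}{\log b}-\frac23 . \]
\end{corollary}

\begin{remark}
For $s<d$ we have $s-d/(d+1)<sd/(d+1)$. So Theorem \ref{thm:A} contradicts Khalil's conjecture and supplies the correct value in its range. We take $\e_d<1/(d+1)$. The dimension in the theorem then exceeds $d-1$, and it is unchanged if the rational hyperplanes are removed from $\Sing(d)$.
\end{remark}

\begin{remark}
Some largeness assumption is needed. If $\mathcal C\ni0$ is a missing digit set, then $\mathcal C\times[0,1]^{d-1}$ contains a $(d-1)$-dimensional cube of singular vectors. The formula fails for this set when $s<d-1/(d+1)$. It also fails for the middle thirds square, where $\{0\}\times\mathcal C$ has dimension $0.630\ldots$ and $s-2/3=0.595\ldots$. We do not determine the dimension in that case. Our $\e_d$ is effective but very small. Self-similarity is needed as well, since there are compact sets of badly approximable vectors with dimension arbitrarily close to $d$.
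\end{remark}

\subsection{Divergent orbits and escape of mass}
Let $G=\mathrm{PSL}(d+1,\R)$ act on the space $X$ of unimodular lattices in $\R^{d+1}$. Given a base point $z_0\in X$, put
\[ g_t=\begin{pmatrix}e^{t/(d+1)}I_d&0\\0&e^{-dt/(d+1)}\end{pmatrix},\qquad u(x)=\begin{pmatrix}I_d&x\\0&1\end{pmatrix},\qquad \Lambda_t(x)=g_tu(-x)z_0 . \]
Let $\Div$ be the set of $x\in\R^d$ for which $\Lambda_t(x)$ diverges as $t\to+\infty$. The \textbf{escape of mass} of $x$ is
\[ \esc(x)=\inf_{Y\subset X\text{ compact}}\ \liminf_{T\to\infty}\frac1T\big|\{t\in[0,T]:\Lambda_t(x)\notin Y\}\big| . \]
When $z_0=\Z^{d+1}$, Dani's correspondence \cite{Da} gives $\Div=\Sing(d)$. Thus Theorem \ref{thm:A} is a special case of the following result.

\begin{thmA}\label{thm:B}
Let $\K$ be as in Theorem \ref{thm:A}. For every $z_0\in X$ we have $\dim_H(\Div\cap\K)=s-d/(d+1)$. Moreover, for every $p\in[0,1]$,
\[ \dim_H\{x\in\K:\esc(x)=p\}=\dim_H\{x\in\K:\esc(x)\geq p\}=s-\frac{pd}{d+1}. \]
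\end{thmA}

\subsection{Prior work}
When $\K$ is a cube, Theorem \ref{thm:B} follows from \cite{Ch,CC}, from Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and from Das, Fishman, Simmons and Urba\'nski \cite{DFSU}. We use these results as inputs.

On fractals, Khalil's method of integral inequalities was extended to weights, matrices and packing dimension by Aggarwal and Ghosh \cite{AG}. Lower bounds for totally irrational singular vectors were obtained by Schleischitz \cite{Sch} and improved by Kim and Park \cite{KP}. The latter bound is $(\frac{d-1}{d+1})^2s$, which is $s/9$ in the plane, and it applies to sets defined by digits in an integer base.

Theorem \ref{thm:A} says that the codimensions of $\K$ and $\Sing(d)$ add. For vectors approximable to a given order, such a formula was predicted by Bugeaud and Durand \cite{BuD}. It was proved for orders near Dirichlet's exponent by He and Liao \cite{HL}; see also \cite{Yu,BHZ}. That problem concerns a limsup set, so one can work at widely separated scales. Singularity constrains all scales at once.

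\subsection{Overview of the proof}
The height function of \cite{Kh} bounds each excursion into the cusp by the worst case, in which the relevant rational point lies in $\K$. We show instead that the successive rational approximations to singular vectors are equidistributed relative to $\K$.

In Section \ref{sec:div} we cover $\Div$ by limit sets of non-autonomous systems of projective maps. Up to time $T$ there are only $e^{o(T)}$ systems. Those whose limit sets have small dimension can be discarded. For each of the others, the positions of the pieces satisfy a Frostman condition with exponent close to $d^2/(d+1)$. By the discreteness of $\mathrm{SL}(d+1,\Z)$, so do the nonlinear parts of the maps. We call such a system a \emph{chain}.

Let $\mu$ be the natural measure on $\K$, and let $\nu$ be the natural measure of a chain. Our main estimate, Theorem \ref{thm:trans}, implies that the difference of a $\mu$-random point and a $\nu$-random point has a continuous density. Boundedness of this density gives the upper bound. The density is also positive on an open set of positions, and $\Div$ is invariant under a dense subgroup of $G$. This gives the lower bound, through an intersection measure as in Mattila \cite{Ma}.

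The estimate is proved in three steps. Section \ref{sec:four} gives Fourier decay for chains, with an exponent depending only on $d$. Section \ref{sec:der} deduces that the derivatives along a chain have almost full dimension in the space of matrices. Section \ref{sec:pos} uses the convolution structure of $\mu$ to transfer this to the position of a piece of the chain relative to the neighbouring pieces of $\K$. Each round of the transfer multiplies the codimension by about $2/(d+1)$. Plancherel's theorem then finishes the proof.

Several ideas have antecedents. Deducing Fourier decay from non-concentration of derivatives goes back to Kaufman \cite{Ka}; see \cite{BD,Li,BKS} for later developments. Raising dimension step by step before applying an $L^2$ bound is the strategy of Bourgain and Gamburd \cite{BG}, used for self-similar measures by B\'enard, He and Zhang \cite{BHZ}. Recovering a point from several random projections is a standard device in discretized projection theory \cite{He}. The proofs in Sections \ref{sec:four}--\ref{sec:pos} are elementary and use none of these results.

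\begin{question}
Does Theorem \ref{thm:A} hold whenever $s\geq d-1/(d+1)$, and for arbitrary rotation groups?
\end{question}

\section{Preliminaries}

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm of a vector and the operator norm of a matrix. The closed unit ball of $\R^d$ is $\Omega$, and $e(x)=e^{2\pi ix}$. A $\delta$-cube is a cube of the grid of mesh $\delta$, and $\Nc_\delta(E)$ is the number of $\delta$-cubes meeting $E$. We set
\[ \beta=\frac d{d+1},\qquad D_p=d-p\beta,\qquad D=D_1=d-1+\frac1{d+1},\qquad \e=d-s . \]
Fix a smooth compactly supported probability density $\chi$ on $\R^d$ which is positive on $5\Omega$. Put $\chi_T(x)=e^{dT}\chi(e^Tx)$.

\subsection{Self-similar measures}\label{sec:ssm}
From now on, $\K$ satisfies the open set condition and has a virtually abelian rotation group. Let $\mu$ be the normalized $s$-dimensional Hausdorff measure on $\K$. For a word $\omega$, write the corresponding composition as $f_\omega=L_\omega+b_\omega$, with $L_\omega$ linear of ratio $\rho_\omega$. For $t\geq0$, let $W(t)$ be the set of words with $\rho_\omega\leq e^{-t}$ which have no proper prefix with this property. These words satisfy $\rho_\omega\geq\rho_{\min}e^{-t}$. By \cite{Hu}, there is $C_\K\geq 2$ such that
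\begin{equation}\label{eq:mu}
\mu=\sum_{\omega\in W(t)}\rho_\omega^s(f_\omega)_*\mu,\qquad C_\K^{-1}r^s\leq\mu(B(x,r))\leq C_\K r^s\quad(x\in\K,\ 0<r\leq1),
\end{equation}
and such that any ball of radius $e^{-t}$ contains $b_\omega$ for at most $C_\K$ words $\omega\in W(t)$.

The linear parts generate a virtually abelian group, which has polynomial growth. After enlarging $C_\K$ we therefore have
\begin{equation}\label{eq:growth}
\#\{L_\omega:\omega\in W(t)\}\leq(C_\K T)^{C_\K}\qquad(0\leq t\leq T,\ T\geq1).
\end{equation}
This is our only use of the assumption on rotations. We also assume that $\K$ and all the $b_\omega$ lie in $C_\K\Omega$, and that $C_\K\geq1/\rho_{\min}$.

\subsection{Projective maps}
The group $G$ acts on $\R^d\subset\mathbb P^d$ by projective maps. Here $u(x)$ is translation by $x$ and $g_t$ is dilation by $e^t$. For $B\in\R^d$ let
\[ \psi_B(y)=\frac y{1+B\cdot y},\qquad J(B,y)=\frac I{1+B\cdot y}-\frac{yB^{\mathsf T}}{(1+B\cdot y)^2}, \]
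so that $J(B,y)$ is the derivative of $\psi_B$ at $y$. One has $\psi_B\psi_{B'}=\psi_{B+B'}$ and $g_t\psi_Bg_{-t}=\psi_{e^{-t}B}$. With $\tilde B=\psi_a(B)$, a direct computation gives
\begin{equation}\label{eq:recentre}
\psi_B(a+z)=\psi_B(a)+J(B,a)\psi_{\tilde B}(z),\qquad J(B,a+z)=J(B,a)J(\tilde B,z).
\end{equation}
For $|B|\leq1/2$ and $y\in\Omega$, the maps $\psi_B$ are uniformly bi-Lipschitz, and $J^{\pm1}$ are bounded Lipschitz functions of $(B,y)$.

We consider maps written in the form
\[ \vp=a_\vp+r_\vp A_\vp\psi_{B_\vp}. \]
The \textbf{ratio} $r_\vp>0$ is part of the data, and ratios multiply under composition. The \textbf{distortion} of $\vp$ is $\max(|A_\vp-I|,|B_\vp|)$. By \eqref{eq:recentre},
\begin{equation}\label{eq:comp}
a_{h\vp}=h(a_\vp),\qquad A_{h\vp}=A_hJ(B_h,a_\vp)A_\vp,\qquad B_{h\vp}=B_\vp+r_\vp A_\vp^{\mathsf T}\psi_{a_\vp}(B_h).
\end{equation}
Suppose that $a_\vp\in\Omega$, $r_\vp\leq1$, and $\vp$ has distortion at most $1/100$. If $h$ has distortion at most $1/100$, then $h\vp$ has distortion at most $1/10$. If $h$ has distortion at most $1/10$, then $|A_{h\vp}-I|\leq1/2$ and $|B_{h\vp}|\leq1/4$.

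\subsection{The space of lattices}
Fix a right invariant Riemannian metric on $G$ with $\dist(g_t,1)\leq|t|$. The \textbf{height} $\hgt(z)=\dist(z,\Z^{d+1})$ is a proper function on $X$, and $|\hgt(gz)-\hgt(z)|\leq\dist(g,1)$. In particular, $\Div$ and $\esc$ can be defined using integer times only.

\begin{lemma}\label{lem:X}
There is $C=C(d)$ such that the following hold.
\begin{enumerate}
\item For $0<r\leq1$ there is a set $X_r\subset X$ with at most $C(1+H)^dr^{-C}$ points of height at most $H$, for every $H\geq 0$, such that every lattice is of the form $\gamma z$ with $z\in X_r$ and $\dist(\gamma,1)\leq r$.
\item A compact set $Y\subset G$ contains $O_Y(e^{C\hgt(z)})$ elements fixing $z\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By reduction theory, every lattice is $k\Delta\Z^{d+1}$, with $k$ in a fixed compact set and $\Delta$ diagonal with entries in $e^\Z$. The length of the shortest vector shows that $|\log\Delta|=O(1+\hgt)$. Letting $k$ run over an $r$-net gives (1). For (2), write $z=g\Z^{d+1}$ with $|g^{\pm1}|\leq e^{O(\hgt(z))}$. Conjugation by $g$ turns the elements in question into integer matrices of norm $O_Y(e^{O(\hgt(z))})$.
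\end{proof}

\begin{lemma}\label{lem:amb}
Let $E$ be the set $\{\esc=p\}$, or let $E=\Div$ and $p=1$. Then $\dim_HE=D_p$. Moreover, $gE\cap\R^d\subset E$ for a dense set of $g\in G$.
\end{lemma}

\begin{proof}
Write $E=E(z_0)$. If $x,gx\in\R^d$, then $P=u(-gx)gu(x)$ fixes $0$. So $P=A\psi_B$, and $g_tPg_{-t}$ is bounded for $t\geq0$. Since
\[ g_tu(-gx)z_0=(g_tPg_{-t})\,g_tu(-x)g^{-1}z_0, \]
we have $gx\in E(z_0)$ if and only if $x\in E(g^{-1}z_0)$. For $z_0=\Z^{d+1}$, the equality $\dim_HE=D_p$ is proved in \cite{CC} for $\Div$, and in \cite[\S3]{DFSU} for $\{\esc=p\}$. It follows for every $z_0$, because $D_p>d-1$. Finally, $g^{-1}z_0$ is commensurable with $z_0$ for a dense set of $g$. For such $g$, Mahler's criterion gives $E(g^{-1}z_0)=E(z_0)$.
\end{proof}

\begin{lemma}\label{lem:KKLM}
For every $z_0\in X$ and $\theta>0$ there are $M$ and $C$ such that, for all $T\geq1$ and all $U$,
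\[ \mathrm{Leb}\big\{x\in\Omega:\hgt(\Lambda_t(x))>M\text{ for at least }U\text{ integers }t\in[0,T]\big\}\leq Ce^{\theta T-\beta U}. \]
\end{lemma}

\begin{proof}
In our normalization, \cite[Theorem 1.5]{KKLM} gives, for every large $L$, a compact set $Y\subset X$ with the following property. For $0<\lambda<1$ and $N\geq1$, consider the $x$ with $|x|<1$ such that $\Lambda_{jL}(x)\notin Y$ for at least $\lambda N$ indices $1\leq j\leq N$. They are covered by $C(z_0)L^{3N}e^{(d-\lambda\beta)LN}$ balls of radius $e^{-LN}$. Take an integer $L$ with $3\log L\leq\theta L$, and take $M=L+\max_Y\hgt$ and $N=\lceil T/L\rceil$.
\end{proof}

\section{Chains and Divergent Trajectories}\label{sec:div}

In this section we state the transversality estimate and deduce Theorem \ref{thm:B} from it. The estimate is proved in the later sections.

\subsection{The transversality estimate}

\begin{definition}\label{def:chain}
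Let $Q\geq2$. A \textbf{$Q$-chain of length $L$} consists of a non-increasing function $r_t$ on $[0,L]$, with $r_0=1$ and $e^{-t}\leq r_t\leq Qe^{-t}$, and of finitely valued random maps $\Phi_{t,t'}$, $0\leq t\leq t'\leq L$, with the following properties.
\begin{enumerate}
\item $\Phi_{t,t''}=\Phi_{t,t'}\Phi_{t',t''}$, and maps attached to non-overlapping intervals are independent.
\item $\Phi_{t,t'}$ has ratio $r_{t'}/r_t$ and distortion at most $1/100$, and it maps $\Omega$ into $\Omega$.
\item If $\vp=\Phi_{t,t'}$ and $Y$ is a ball of radius $\vr\geq e^{-(t'-t)}$, then
\[ \P(a_\vp\in Y)\leq Q\vr^D,\qquad\P(B_\vp\in Y)\leq Q\vr^D . \]
\end{enumerate}
\end{definition}

\begin{theorem}[Transversality]\label{thm:trans}
There are $C,\eta_0>0$, depending only on $d$, such that the following holds. Let $T\geq1$ and $Q\geq(C_\K T)^{C_\K}e^{\e T}$, and let $\Phi$ be a $Q$-chain of length $2T$. Let $h$ have ratio $1$ and distortion at most $1/10$. Let $\mu_1$ be the image of $\mu$ under a similarity of ratio in $[\rho_{\min},1]$. Then, for every $y\in\Omega$,
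\[ \Big|\E\,\big(\mu_1*(\chi_T-\chi_{T-1})\big)\big(h\Phi_{0,2T}(y)\big)\Big|\leq CQ^Ce^{-\eta_0T}. \]
\end{theorem}

\subsection{Coding of trajectories}
Fix $z_0\in X$ and a small constant $c_0=c_0(d)>0$. Put $t_i=i(i+1)$ for $i\geq0$, and for $i\geq1$ put
\[ \tau_i=t_i-t_{i-1}=2i,\qquad \epsilon_i=c_0i^{-2},\qquad V_i=\tfrac12\Omega\cap\tfrac{e^{-\tau_i}}{8d}\Z^d . \]
For each $i\geq1$, $z\in X$ and $v\in V_i$, use Lemma \ref{lem:X} to choose, once and for all, a factorization
\[ g_{\tau_i}u(-v)z=\gamma z^+,\qquad z^+\in X_{\epsilon_i},\quad\dist(\gamma,1)\leq\epsilon_i . \]
We attach three objects to the pair $(z,v)$ at level $i$. Its \textbf{successor} is $z^+$. Its \textbf{map} is $u(v)g_{-\tau_i}\gamma$, which has ratio $e^{-\tau_i}$ and sends the lattice $z^+$ to $z$. Its \textbf{label} is the list of numbers
\[ \#\{t\in\Z\cap[0,\tau_i):\hgt(g_tu(-v)z)\leq M\},\qquad M=1,\dots,\lfloor\sqrt i\rfloor . \]

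Given a sequence $\iota=(z_i,l_i)_{i\geq1}$, let $V_i(\iota)$ be the set of $v\in V_i$ such that $(z_{i-1},v)$ has successor $z_i$ and label $l_i$. We call $\iota$ an \textbf{itinerary} if all these sets are non-empty. Let $\nu$ be the product of the uniform measures on the $V_i(\iota)$, and let $N_n=\prod_{i\leq n}\#V_i(\iota)$.

For $\mathbf v=(v_i)\in\prod_iV_i(\iota)$, let $\vp_i$ be the map of $(z_{i-1},v_i)$, and put $\Psi_{i,j}=\vp_{i+1}\cdots\vp_j$. Then $\Psi_{i,j}z_j=z_i$. For a word $w=(v_1,\dots,v_n)$ we write $\Psi_w=\Psi_{0,n}$, and $[w]$ for its cylinder. Finally, let $\pi(\mathbf v)=\lim_n\Psi_{0,n}(0)$, and let $S(\iota)$ be the image of $\pi$.

\begin{lemma}\label{lem:code}
If $c_0$ is small enough, there is an integer $C_0=C_0(d)$ such that the following hold.
\begin{enumerate}
\item Each $\Psi_{i,j}$ has distortion at most $1/100$, and $\Psi_{i,j}(\Omega)\subset\frac45\Omega$ if $i<j$.
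\item Fix $\iota$ and a ball of radius $e^{-(t_j-t_i)}$. Then $\Psi_{i,j}(\Omega)$ meets this ball for at most $C_0^{j-i}$ words $(v_{i+1},\dots,v_j)$.
\item The sets $S(\iota)$ cover $\frac14\Omega$.
\item We have $\hgt(z_n)=O(t_n)$. The number of initial segments of length $n$ of itineraries is $e^{o(t_n)}$.
\item If $x=\pi(\mathbf v)$ and $0\leq t\leq\tau_{i+1}$, then $\dist\big(\Lambda_{t_i+t}(x),g_tu(-v_{i+1})z_i\big)\leq C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\vp_j$ has distortion at most $C\epsilon_j$, and $\vp_j(\Omega)\subset B(v_j,2e^{-\tau_j})\subset\frac45\Omega$. Induction on $j$ in \eqref{eq:comp} gives $|B_{\Psi_{i,j}}|\leq2C\epsilon_j$. Hence $A_{\Psi_{i,j}}$ is a product of matrices $I+O(\epsilon_l)$, $i<l\leq j$, and $\sum\epsilon_l\leq2c_0$.

(2) Suppose the letters before $v_l$ are chosen. The preimage of the ball under $\Psi_{i,l-1}|_\Omega$ has diameter at most $4e^{-\tau_l}$, and it must meet $\vp_l(\Omega)$. This leaves $O(1)$ choices of $v_l$.

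(3) Start from $y_0=x\in\frac14\Omega$. Given $z_{i-1}$ and $y_{i-1}\in\frac14\Omega$, choose $v_i\in V_i$ within $e^{-\tau_i}/8$ of $y_{i-1}$. Let $z_i$, $l_i$ and $\vp_i$ be the successor, label and map of $(z_{i-1},v_i)$. Then $y_i=\vp_i^{-1}(y_{i-1})=\gamma^{-1}(e^{\tau_i}(y_{i-1}-v_i))$ lies in $\frac14\Omega$. Since $x=\Psi_{0,i}(y_i)$ for all $i$, we get $x=\pi(\mathbf v)$.

(4) We have $\hgt(z_i)\leq\hgt(z_{i-1})+\tau_i+O(1)$. By Lemma \ref{lem:X}, there are polynomially many possible $z_i$. There are at most $(2i+1)^{\sqrt i}$ labels. The product of these counts over $i\leq n$ is $e^{o(n^2)}$.

(5) Write $x=\Psi_{0,i}(y)$ with $y\in\vp_{i+1}(\Omega)$. By (1) and \eqref{eq:recentre}, the map $P=g_{t_i}u(-x)\Psi_{0,i}u(y)$ has the form $A\psi_B$ with distortion at most $1/10$. As $z_0=\Psi_{0,i}z_i$,
\[ \Lambda_{t_i+t}(x)=g_tPu(-y)z_i=(g_tPg_{-t})\,u\big(e^t(v_{i+1}-y)\big)\,g_tu(-v_{i+1})z_i . \]
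The first two factors on the right are bounded.
\end{proof}

Let $x,x'\in S(\iota)$, let $M$ be a positive integer, and let $\sqrt i\geq M+C_0$. Comparing both orbits with the label $l_i$ by means of (5) gives
\begin{equation}\label{eq:label}
\#\{t\in\Z\cap[t_{i-1},t_i):\hgt\Lambda_t(x')\leq M\}\leq\#\{t\in\Z\cap[t_{i-1},t_i):\hgt\Lambda_t(x)\leq M+2C_0\}.
\end{equation}
Since $t_{i+1}/t_i\to1$, the function $\esc$ is constant on $S(\iota)$. Likewise, $S(\iota)$ is either contained in $\Div$ or disjoint from it.

\subsection{Regular itineraries}
Fix $p\in[0,1]$. Call $\iota$ \textbf{$\theta$-thin} if $N_n\leq e^{(D_p-\theta)t_n}$ for infinitely many $n$. Call it \textbf{$(\sigma,R)$-regular} if
\[ |\log N_n-D_pt_n|\leq\sigma t_n+R\quad\text{and}\quad\hgt(z_n)\leq\sigma t_n+R\qquad\text{for all }n\geq0 . \]

\begin{lemma}\label{lem:dich}
Let $0<\theta<1$.
\begin{enumerate}
\item The union of the sets $S(\iota)$ over all $\theta$-thin $\iota$ has dimension at most $D_p-\theta$.
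\item Suppose $\esc\geq p$ on $S(\iota)$. Then
\begin{equation}\label{eq:Nn}
\log N_n\leq D_pt_n-\beta\hgt(z_n)+o(t_n).
\end{equation}
If, in addition, $\iota$ is not $\theta$-thin, then it is $(2\theta,R)$-regular for some $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lem:code}(4), the initial segments with $N_n\leq e^{(D_p-\theta)t_n}$ give at most $e^{(D_p-\theta+o(1))t_n}$ sets $\Psi_w(\Omega)$ of level $n$. Each has diameter at most $3e^{-t_n}$. Every point of the union lies in such a set for infinitely many $n$, and the bound follows.

(2) Fix $\theta'>0$, and take $M$ from Lemma \ref{lem:KKLM} applied with $\theta'$. Let $Z\subset\Omega$ be the $e^{-t_n}$-neighbourhood of $S(\iota)$. By Lemma \ref{lem:code}(2), $\mathrm{Leb}(Z)\geq e^{-O(n)}N_ne^{-dt_n}$.

Up to time $t_n$, the orbit of any $x\in Z$ stays within bounded distance of the orbit of a point of $S(\iota)$. By \eqref{eq:label}, its height exceeds $M$ at no fewer than $(p-o(1))t_n$ integer times $t<t_n$, uniformly in $x$. Its height at time $t_n$ is $\hgt(z_n)+O(1)$. So its height also exceeds $M$ at no fewer than $\hgt(z_n)-M-O(1)$ integer times in $[t_n,t_n+\hgt(z_n)]$. Lemma \ref{lem:KKLM} now gives
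\[ \log\mathrm{Leb}(Z)\leq-\beta pt_n-\beta\hgt(z_n)+O(\theta't_n)+o(t_n). \]
As $\theta'$ is arbitrary, this proves \eqref{eq:Nn}. The last assertion follows because $\beta\geq2/3$.
\end{proof}

Let $\iota$ be an itinerary and $n\geq0$. For $t\geq0$, let $i(t)$ be the largest $i$ with $t_i\leq t_n+t$. With $\mathbf v$ distributed according to $\nu$, put
\begin{equation}\label{eq:chain}
\Phi_{t,t'}=\Psi_{i(t),i(t')},\qquad r_t=e^{t_n-t_{i(t)}} .
\end{equation}

\begin{lemma}\label{lem:chain}
Let $\iota$ be $(\sigma,R)$-regular, with $\sigma>0$. For every $T\geq1$, \eqref{eq:chain} defines a $Q$-chain of length $2T$ with $Q=C(\sigma,R)e^{C_1\sigma(t_n+T)}$. Here $C_1$ depends only on $d$.
\end{lemma}

\begin{proof}
Every index $j$ involved satisfies $j^2\leq t_j\leq t_n+2T$. Factors $e^{O(j+1)}$ are therefore absorbed in $Q$. This gives the bound on $r_t$, and only property (3) remains. Let $i=i(t)$, $j=i(t')$ and $e^{-(t'-t)}\leq\vr\leq1$, and let $Y$ be a ball of radius $\vr$.

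Take the largest $l\in[i,j]$ with $e^{-(t_l-t_i)}\geq\vr$. Then $e^{-(t_l-t_i)}\leq e^{2j+2}\vr$. The point $a_{\Psi_{i,j}}$ lies in $\Psi_{i,l}(\Omega)$. By Lemma \ref{lem:code}(2), it belongs to $Y$ with probability at most $C_0^jN_i/N_l$. This is at most $Q\vr^D$, by regularity and because $D_p\geq D$.

Next take the smallest $l\in[i,j]$ for which $\tau=t_j-t_l$ satisfies $e^{-\tau}\geq\vr$. Again $e^{-\tau}\leq e^{2j+2}\vr$. If $B_{\Psi_{i,j}}\in Y$, then by \eqref{eq:comp} the vector $B_{\Psi_{l,j}}$ lies in a fixed ball of radius $O(e^{-\tau})$. Let $\Psi=u(a)g_{-\tau}A\psi_B$ and $\Psi'=u(a')g_{-\tau}A'\psi_{B'}$ be two values of $\Psi_{l,j}$ with this property. The element
\[ \Psi'\Psi^{-1}=u(a')A'\,\psi_{e^\tau(B'-B)}\,A^{-1}u(-a) \]
fixes the lattice $z_l$ and lies in a compact subset of $G$ depending only on $d$. By Lemma \ref{lem:X}(2), there are $O(e^{C\hgt(z_l)})$ such values. Each comes from at most $C_0^j$ words. Thus
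\[ \P(B_{\Psi_{i,j}}\in Y)=O\big(C_0^je^{C\hgt(z_l)}N_l/N_j\big), \]
which is again at most $Q\vr^D$.
\end{proof}

Let $\mathcal U\subset G$ be the open set of maps of ratio $1$ and distortion less than $1/100$. It contains all translations. For $g\in\mathcal U$, a word $w$ of length $n\geq0$, and an integer $T\geq0$, define
\[ I_T(w,g)=\int_{[w]}(\mu*\chi_{t_n+T})\big(g\pi(\mathbf v)\big)\,d\nu(\mathbf v). \]

\begin{proposition}\label{prop:density}
There are $\sigma_0,C_2>0$, depending only on $d$, with the following property. Suppose $\e\leq\sigma_0$, $0<\sigma\leq\sigma_0$, and $\iota$ is $(\sigma,R)$-regular. Then $I_T(w,g)$ converges as $T\to\infty$, uniformly in $g\in\mathcal U$, and
\[ I_T(w,g)\leq C(\K,\sigma,R)\,N_n^{-1}e^{(\e+C_2\sigma)t_n}. \]
\end{proposition}

\begin{proof}
By \eqref{eq:mu}, $I_0(w,g)=O_\K(N_n^{-1}e^{\e t_n})$. Let $T\geq1$. The map $h=g_{t_n}g\Psi_w$ has ratio $1$ and distortion at most $1/10$. For $\omega\in W(t_n)$ let $\mu_\omega$ be the image of $\mu$ under $g_{t_n}f_\omega$. Then \eqref{eq:mu} gives
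\[ I_T(w,g)-I_{T-1}(w,g)=N_n^{-1}\sum_{\omega\in W(t_n)}\rho_\omega^se^{dt_n}\,\E\,\big(\mu_\omega*(\chi_T-\chi_{T-1})\big)\big(h\Phi_{0,2T}(y)\big). \]
Here $\Phi$ is the chain \eqref{eq:chain}, and $y\in\Omega$ depends only on later letters, so we may condition on it. Only $O_\K(1)$ terms are non-zero, and $\rho_\omega^se^{dt_n}\leq e^{\e t_n}$.

By Lemma \ref{lem:chain}, Theorem \ref{thm:trans} applies with $Q=C(\K,\sigma,R)e^{C_1\sigma(t_n+T)+\e T}$. It bounds each expectation by a constant times
\[ \exp\big(C_2\sigma t_n+C_2(\sigma+\e)T-\eta_0T\big), \]
where $C_2=C_2(d)$. Take $\sigma_0=\min\{\eta_0/(4C_2),1/(d+1)\}$ and sum over $T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Let $\e_d=\sigma_0/2$. Replacing $(z_0,\K)$ by $(u(-x_0)z_0,\K-x_0)$ translates all the sets in the theorem. So we may move the origin freely.

\smallskip
\emph{The upper bound.} Since $\Div\subset\{\esc=1\}$, it suffices to show that $\{\esc\geq p\}\cap\K\cap\frac14\Omega$ has dimension at most $D_p-\e$. This set is covered by those $S(\iota)$ on which $\esc\geq p$. The $\e_d$-thin itineraries contribute dimension at most $D_p-\e_d\leq D_p-\e$.

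Fix $\theta>0$. By Lemma \ref{lem:dich}(2), for each remaining itinerary there is an integer $R$ such that it is $(\sigma_0,R)$-regular and $\log N_n\leq(D_p+\theta)t_n+R$ for all $n$. By countable stability we may fix $R$.

Let $w$ have length $n$, and suppose that $\Psi_w(\Omega)$ meets $\K$. By \eqref{eq:mu} and the choice of $\chi$, we have $\mu*\chi_{t_n}\geq c_\K e^{\e t_n}$ on $\Psi_w(\Omega)$, for some $c_\K>0$. On the other hand, $I_{t_n}(\varnothing,1)\leq C(\K,\sigma_0,R)$ by Proposition \ref{prop:density}. Hence the number of such $w$ is $O(N_ne^{-\e t_n})$, uniformly in $\iota$.

Now sum over the $e^{o(t_n)}$ initial segments. This covers the part of $\K$ under consideration by $e^{(D_p-\e+\theta+o(1))t_n}$ sets of diameter at most $3e^{-t_n}$. Let $n\to\infty$ and then $\theta\to0$.

\smallskip
\emph{The lower bound.} Let $E$ be as in Lemma \ref{lem:amb}, and let $0<\theta\leq\sigma_0/2$. Choose the origin so that $\dim_H(E\cap\frac14\Omega)>D_p-\theta$. By Lemma \ref{lem:dich}, some itinerary $\iota$ with $S(\iota)\subset E$ is not $\theta$-thin, and it is $(2\theta,R)$-regular for some $R$.

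By Proposition \ref{prop:density}, the function $F(g)=\lim_TI_T(\varnothing,g)$ is continuous on $\mathcal U$. The functions $x\mapsto I_T(\varnothing,u(x))$ are probability densities supported in a common ball. Hence $\int F(u(x))\,dx=1$, and $F>0$ on a non-empty open set. Lemma \ref{lem:amb} provides $g\in\mathcal U$ with $F(g)>0$ and $gS(\iota)\subset E$.

The formula $\lambda([w])=\lim_TI_T(w,g)$ is additive on cylinders. It therefore defines a measure $\lambda$ on $\prod_iV_i(\iota)$, of mass $F(g)$. If $g\Psi_w(\Omega)$ misses $\K$, then $\lambda([w])=0$. So $(g\pi)_*\lambda$ is supported on $\K\cap gS(\iota)\subset\K\cap E$.

By Lemma \ref{lem:code}(2) and Proposition \ref{prop:density}, this measure gives a ball of radius $e^{-t_n}$ mass at most
\[ e^{O(n)}\exp\big(-(D_p-\theta-\e-2C_2\theta)t_n\big). \]
Since $t_{n+1}/t_n\to1$, the mass distribution principle yields $\dim_H(\K\cap E)\geq D_p-\e-(1+2C_2)\theta$. Let $\theta\to0$, and note that $D_p-\e=s-p\beta$. \qed

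\section{Fourier Decay of Chains}\label{sec:four}

\subsection{Conventions}
In the rest of the paper, $\Phi$ is a $Q$-chain. We write $a\lesssim b$ if $a\leq CQ^Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. Given a scale $\delta\in(0,1]$, a quantity is \textbf{negligible} if it is $\lesssim\delta^\eta$ for some $\eta>0$.

The constants $C$ and $\eta$ depend only on $d$ and on the auxiliary parameters $\theta,\kappa,\alpha,m,k$ below, which are eventually chosen in terms of $d$. They never depend on $Q$, on $\delta$, or on the chain. A $Q$-chain is a $Q'$-chain for every $Q'\geq Q$. Hence, when a hypothesis is stated with $\lesssim$, its implied constant affects the constant $C$ in the conclusion, but not the exponents. A \emph{family} $E(\vp)$ assigns a set to each value of a random map $\vp$.

We use three facts repeatedly. Let $\vp=\Phi_{t,t'}$.
\begin{enumerate}
\item[(F1)] For $e^{-(t'-t)}\leq\vr\leq1$, each of $a_\vp$ and $B_\vp$ lies within $O(\vr)$ of a given hyperplane with probability $\lesssim\vr^{1/(d+1)}$. Indeed, the relevant part of $\Omega$ is covered by $O(\vr^{1-d})$ balls of radius $\vr$.
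\item[(F2)] If $|B_h|\leq1/2$, then $|B_{h\vp}-B_\vp|\lesssim e^{-(t'-t)}$, by \eqref{eq:comp}.
\item[(F3)] For a finite positive measure $\sigma$ on $\R^n$, the three quantities
\[ (\sigma\times\sigma)\{|x-x'|\leq\vr\},\qquad\sum_{\vr\text{-cubes }q}\sigma(q)^2,\qquad\vr^n\int_{|\xi|\leq1/\vr}|\hat\sigma(\xi)|^2\,d\xi \]
are comparable. They change by a factor $\approx1$ when $\vr$ does. This is a standard consequence of Plancherel's theorem.
\end{enumerate}

\begin{lemma}\label{lem:level}
Let $V\subset\R^n$ be a product of balls of radius at least $1/2$, and let $Y\subset\R^d$ have diameter $\lesssim\delta$. Suppose that $F:V\times Y\to\mathbb C$ has Lipschitz constant $\lesssim1/\delta$, and that $\int_V|F(v,B)|^2dv\lesssim\delta^\gamma$ for each $B\in Y$. Then, for $\theta>0$,
\[ \Nc_\delta\big\{v:|F(v,B)|\geq\delta^\theta\text{ for some }B\in Y\big\}\lesssim\delta^{\gamma-n-(n+d+2)\theta}. \]
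\end{lemma}

\begin{proof}
Choose $\vr\approx\delta^{1+\theta}$, with $\vr\leq\delta$, so that $F$ varies by at most $\delta^\theta/2$ over distances $2\vr$. Take a $\vr$-net of $Y$ with $\lesssim\delta^{-d\theta}$ points. For each $v$ in the set, some net point $B$ satisfies $|F(\cdot,B)|\geq\delta^\theta/2$ on $V\cap B(v,\vr)$. By Chebyshev's inequality, each net point accounts for $\lesssim\delta^{\gamma-2\theta}\vr^{-n}$ cubes.
\end{proof}

\subsection{The decay estimate}

\begin{proposition}\label{prop:four}
There is $\eta_1=\eta_1(d)>0$ such that, whenever $|B|\leq1/4$, $y\in\Omega$ and $0<|\xi|\lesssim e^{t'-t}$,
\[ \big|\E\,e\big(\xi\cdot\psi_B\Phi_{t,t'}(y)\big)\big|\lesssim|\xi|^{-\eta_1}. \]
\end{proposition}

\begin{proof}
We may assume $|\xi|\geq1$. Put $u_1=-1$ and $u_{j+1}=(2u_j+D)/3$. Then $u_j$ increases to $D$, and $2u_{j+1}<u_j+D$. As $D>d/2$, we can fix $m$ with $u_m>d-D$. Define $\ell$ by $(m+1)\ell=\min(\log|\xi|,t'-t)$, and let $\delta=e^{-\ell}$. Thus $|\xi|\approx\delta^{-m-1}$. Write
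\[ \vp_j=\Phi_{t+(j-1)\ell,\,t+j\ell},\qquad h_j=\psi_B\vp_1\cdots\vp_j,\qquad\zeta_j=A_{h_j}^{\mathsf T}\xi/|\xi|,\qquad B_j=B_{h_j}. \]
By \eqref{eq:comp}, $|B_j|\leq1/2$, and $|\zeta_j|$ lies between two positive absolute constants.

\smallskip
\emph{Claim.} Let $1\leq j\leq m$. For every family with $\Nc_\delta(E(\vp_j))\lesssim\delta^{-u_j}$, the probability that $\zeta_j\in E(\vp_j)$ is negligible.

\smallskip
For $j=1$, either all the sets are empty or $1\lesssim\delta$, so the claim holds. Assume it for $j$. Let $\vp',\vp''$ be independent copies of $\vp_{j+1}$, and put $a'=a_{\vp'}$, $a''=a_{\vp''}$ and $z=a''-a'$. By \eqref{eq:comp} and the Cauchy--Schwarz inequality, $\P(\zeta_{j+1}\in E(\vp_{j+1}))^2$ is at most the probability that
\begin{equation}\label{eq:two}
\zeta':=J(B_j,a')^{\mathsf T}\zeta_j\in A_{\vp'}^{-\mathsf T}E(\vp')\quad\text{and}\quad\zeta'':=J(B_j,a'')^{\mathsf T}\zeta_j\in A_{\vp''}^{-\mathsf T}E(\vp'').
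\end{equation}
Let $\theta>0$ be small. By (F1) applied to $a''$, we may discard the event $|\zeta'\cdot z|<\delta^\theta$.

Off this event, we can recover $(\zeta_j,B_j)$ from $(\zeta',\zeta'')$. Let $\tilde B=\psi_{a'}(B_j)$ and
\[ w=1+\tilde B\cdot z=\frac{1+B_j\cdot a''}{1+B_j\cdot a'}\in[1/3,3]. \]
By \eqref{eq:recentre}, $\zeta''=\zeta'/w-(\zeta'\cdot z)\tilde B/w^2$. Therefore
\[ w^2=\frac{\zeta'\cdot z}{\zeta''\cdot z},\qquad\tilde B=\frac{w\zeta'-w^2\zeta''}{\zeta'\cdot z},\qquad B_j=\psi_{-a'}(\tilde B),\qquad\zeta_j=J(B_j,a')^{-\mathsf T}\zeta' . \]
So $(\zeta',\zeta'')$, known up to $O(\delta)$, determines $(\zeta_j,B_j)$ up to $O(\delta^{1-2\theta})$. For fixed $\vp',\vp''$, the conditions \eqref{eq:two} thus place $(\zeta_j,B_j)$ in a set $E'\subset\R^{2d}$ with
\[ \Nc_\delta(E')\lesssim\delta^{-2u_{j+1}-4d\theta}\leq\delta^{-u_j-D+\theta}, \]
provided $\theta$ is small enough.

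Call a $\delta$-cube in the $B$ variable heavy if more than $\delta^{-u_j}$ of the $\delta$-cubes meeting $E'$ project to it. There are $\lesssim\delta^{\theta-D}$ heavy cubes. By (F2) and Definition \ref{def:chain}(3), $B_j$ lies in one of them with probability $\lesssim\delta^\theta$. Otherwise, $\zeta_j$ lies in the union of the fibres of $E'$ over the non-heavy cubes within distance $\lesssim\delta$ of $B_{\vp_j}$. This union depends only on $\vp_j$, and it meets $\lesssim\delta^{-u_j}$ cubes. The induction hypothesis now proves the claim.

\smallskip
Condition on $\vp_1,\dots,\vp_m$. The conditional expectation of the exponential has modulus $|F(\zeta_m,B_m)|$, where
\[ F(\zeta,B')=\E\,e\big(R\,\zeta\cdot\psi_{B'}(Z)\big),\qquad Z=\Phi_{t+m\ell,t'}(y),\qquad R=r_{h_m}|\xi|\approx1/\delta . \]
Since $t'-t-m\ell\geq\ell$, the point $Z$ lies in a given ball of radius $\delta$ with probability $\lesssim\delta^D$. By (F3), the integral of $|F(\cdot,B')|^2$ over a fixed ball is $\lesssim\delta^D$ for $|B'|\leq1/2$.

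Apply Lemma \ref{lem:level}, letting $B'$ range over the vectors allowed by (F2) for the given $\vp_m$. The inequality $|F(\zeta_m,B_m)|\geq\delta^\theta$ then forces $\zeta_m$ into a set $E(\vp_m)$ with $\Nc_\delta(E(\vp_m))\lesssim\delta^{D-d-(2d+2)\theta}$. For small $\theta$ the claim applies, because $u_m>d-D$. Hence $\E|F(\zeta_m,B_m)|$ is negligible.
\end{proof}

\section{Flattening of Derivatives}\label{sec:der}

In this section we show that the derivative of a long composition is spread over a set of matrices of almost full dimension, even when its last factor is known. From now on, $h$ is a fixed map of ratio $1$ and distortion at most $1/10$.

\begin{proposition}\label{prop:der}
For every $\theta>0$ there is $m$ with the following property. Let $\delta=e^{-\ell}$, $t\geq m\ell$ and $\vp=\Phi_{t-\ell,t}$. For every family of sets $E(\vp)$ of $d\times d$ matrices with $\Nc_\delta(E(\vp))\lesssim\delta^{\theta-d^2}$, the probability that $A_{h\Phi_{0,t}}\in E(\vp)$ is negligible.
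\end{proposition}

Divide $[t-m\ell,t]$ into $m$ intervals of length $\ell$, with maps $\vp_1,\dots,\vp_m=\vp$. Define
\[ M_1=A_{h\Phi_{0,t-(m-1)\ell}},\qquad M_{i+1}=M_iJ(B_{\vp_i},a_{\vp_{i+1}})A_{\vp_{i+1}} . \]
These matrices and their inverses are bounded in terms of $m$. By \eqref{eq:comp} and (F2),
\begin{equation}\label{eq:Mm}
|M_m-A_{h\Phi_{0,t}}|\lesssim\delta .
\end{equation}
Let $M_i^*$ be a copy of $M_i$ which is conditionally independent of it given $\vp_i$. Put
\[ \mathcal E_i(\vr)=\vr^{-d^2}\,\P(|M_i-M_i^*|\leq\vr). \]

\begin{lemma}\label{lem:flat}
There is $\eta_2>0$, depending only on $d$, such that for $i<m$ and $\delta\leq\vr\leq1$,
\[ \mathcal E_{i+1}(\vr)\lesssim\vr^{\eta_2}\mathcal E_i(\vr)+\mathcal E_i(\vr^{5/6}). \]
\end{lemma}

\begin{proof}
Let $(\phi,M)$ and $(\phi',M')$ be independent copies of $(\vp_i,M_i)$, independent of $\vp_{i+1}$. Put $a=a_{\vp_{i+1}}$. The common right factor $A_{\vp_{i+1}}$ can be cancelled, so we must bound the probability of
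\begin{equation}\label{eq:coll}
|MJ(B_\phi,a)-M'J(B_{\phi'},a)|\leq2\vr .
\end{equation}

\emph{Linearization.} Write $\vp_{i+1}=\vp^\flat\vp^\sharp$, where the interval of $\vp^\flat$ has length $\frac23\log(1/\vr)$. Condition on $\vp^\flat$; all the bounds below are uniform in its value. Then $a=a_0+z$, where $a_0=a_{\vp^\flat}$ and
\[ z=r_{\vp^\flat}A_{\vp^\flat}\psi_{B_{\vp^\flat}}\vp^\sharp(0),\qquad r_{\vp^\flat}\approx\vr^{2/3}. \]
The interval of $\vp^\sharp$ has length at least $\frac13\log(1/\vr)$. So Proposition \ref{prop:four} gives
\begin{equation}\label{eq:zdecay}
|\E\,e(\xi\cdot z)|\lesssim\vr^{\eta_1/12}\qquad\text{for }\vr^{-3/4}\lesssim|\xi|\lesssim\vr^{-1}.
\end{equation}

Let $H=MJ(B_\phi,a_0)$ and $\tilde B=\psi_{a_0}(B_\phi)$, and define $H'$ and $\tilde B'$ in the same way. Put $W=\tilde B-\tilde B'$ and $S(B,z)=zB^{\mathsf T}+(B\cdot z)I$. By \eqref{eq:recentre},
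\[ MJ(B_\phi,a)=H-HS(\tilde B,z)+O(|z|^2). \]
Thus \eqref{eq:coll} implies $|H-H'|\lesssim\vr^{2/3}$. Cover the set of possible values of $H$ by boundedly overlapping balls $q$ of radius $\approx\vr^{2/3}$, with centres $H_q$ in that set, so that every such pair $H,H'$ lies in a common ball. For such a ball $q$, \eqref{eq:coll} implies
\begin{equation}\label{eq:lin}
|H-H'-H_qS(W,z)|\lesssim\vr .
\end{equation}

\emph{Fourier inversion.} Let $\sigma_{\phi,q}$ be the restriction to $q$ of the conditional law of $H$ given $\phi$. For the trace inner product on matrices,
\[ \langle\Xi,H_qS(W,z)\rangle=z\cdot\Xi_qW,\qquad\text{where }\Xi_q=H_q^{\mathsf T}\Xi+\tr(H_q^{\mathsf T}\Xi)I . \]
Note that $|\Xi_q|\approx|\Xi|$. Majorize the indicator of \eqref{eq:lin} by a non-negative function whose Fourier transform is $\lesssim\vr^{d^2}$ and is supported in $\{|\Xi|\leq1/\vr\}$. This shows that $\vr^{-d^2}$ times the probability of \eqref{eq:coll} is
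\begin{align}
&\lesssim\sum_q\int_{|\Xi|\leq1/\vr}\E_{\phi,\phi'}\Big[|\hat\sigma_{\phi,q}(\Xi)|\,|\hat\sigma_{\phi',q}(\Xi)|\,|\E_z\,e(z\cdot\Xi_qW)|\Big]\,d\Xi\notag\\
&\leq\E_\phi\sum_q\int_{|\Xi|\leq1/\vr}|\hat\sigma_{\phi,q}(\Xi)|^2\ \E_{\phi'}|\E_z\,e(z\cdot\Xi_qW)|\,d\Xi .\label{eq:schur}
\end{align}
The second line uses $2xy\leq x^2+y^2$ and the symmetry between $\phi$ and $\phi'$.

Given $\phi$, the matrix $H$ is a bi-Lipschitz image of $M$. By (F3) and the bounded overlap,
\[ \E_\phi\sum_q\int_{|\Xi|\leq1/\vr'}|\hat\sigma_{\phi,q}(\Xi)|^2\,d\Xi\lesssim\mathcal E_i(\vr')\qquad\text{for every }\vr'>0 . \]
So the frequencies $|\Xi|\leq\vr^{-5/6}$ contribute $\lesssim\mathcal E_i(\vr^{5/6})$ to \eqref{eq:schur}.

Now fix $\phi$, $q$ and $\Xi$ with $\vr^{-5/6}\leq|\Xi|\leq\vr^{-1}$. Let $v$ be the unit vector in the direction of the longest row of $\Xi_q$, and put $c=v\cdot\tilde B$. Then $|c|\leq1/2$ and
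\[ -v\cdot W=\frac{(v-ca_0)\cdot B_{\phi'}-c}{1+a_0\cdot B_{\phi'}} . \]
By (F1), the inequality $|v\cdot W|\leq\vr^{1/12}$ holds with $\phi'$-probability $\lesssim\vr^{1/(12(d+1))}$. Otherwise $|\Xi_qW|\gtrsim\vr^{-3/4}$, and \eqref{eq:zdecay} applies. Hence these frequencies contribute $\lesssim\vr^{\eta_2}\mathcal E_i(\vr)$, with $\eta_2=\frac1{12}\min(\eta_1,\frac1{d+1})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:der}]
Put $\gamma_1=d^2$ and $\gamma_{i+1}=\max(\gamma_i-\eta_2,5\gamma_i/6)$. Then $\gamma_i\to0$, so we can choose $m$ with $\gamma_m\leq\theta/2$. By Lemma \ref{lem:flat} and induction, $\mathcal E_i(\vr)\lesssim\vr^{-\gamma_i}$ for $\delta\leq\vr\leq1$.

By \eqref{eq:Mm}, the event in the proposition places $M_m$ in one of $\lesssim\delta^{\theta-d^2}$ $\delta$-cubes determined by $\vp_m$. By the Cauchy--Schwarz inequality and (F3), its probability is
\[ \lesssim\big(\delta^{\theta-d^2}\cdot\delta^{d^2}\mathcal E_m(\delta)\big)^{1/2}\lesssim\delta^{\theta/4}.\qedhere \]
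\end{proof}

\section{Relative Positions and Transversality}\label{sec:pos}

In this section we bring in the self-similar measure and prove Theorem \ref{thm:trans}. We keep the hypotheses of that theorem.

\subsection{The convolution structure}
Let $0<T_0<\dots<T_k\leq T$. A \textbf{digit system} for these times is a sequence of finite sets $\B_0,\dots,\B_k\subset\R^d$ with two properties. First, every ball of radius $e^{-T_j}$ contains $\lesssim1$ points of $\B_j$. Second, $|b|\lesssim e^{-T_{j-1}}$ for $b\in\B_j$ and $j\geq1$.

Write $\B_{\leq j}=\B_0+\dots+\B_j$. Choosing the summands one at a time, we see that a ball of radius $e^{-T_j}$ contains $b_0+\dots+b_j$ for only $\lesssim1$ tuples $(b_0,\dots,b_j)$.

\begin{lemma}\label{lem:split}
The measure $\mu_1$ is a sum of $\lesssim1$ measures of the form
\begin{equation}\label{eq:split}
\sum_{b\in\B_{\leq k}}m_b\,u(b)_*\mu',\qquad0\leq m_b\lesssim e^{-dT_k},
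\end{equation}
where $(\B_j)$ is a digit system and $\mu'$ is the image of $\mu$ under a linear similarity of ratio $\approx e^{-T_k}$.
\end{lemma}

\begin{proof}
It suffices to treat $\mu_1=\mu$. The general case follows by applying the similarity and absorbing its translation in $\B_0$. Put $T_{-1}=0$. Iterating \eqref{eq:mu} writes $\mu$ as a sum over tuples of words $\omega_j\in W(T_j-T_{j-1})$, $0\leq j\leq k$. Each tuple contributes, with weight at most $e^{-sT_k}$, the image of $\mu$ under
\[ x\mapsto b_{\omega_0}+L_{\omega_0}b_{\omega_1}+\dots+L_{\omega_0}\cdots L_{\omega_{k-1}}b_{\omega_k}+L_{\omega_0}\cdots L_{\omega_k}x . \]
Group the tuples according to their linear parts $(L_0,\dots,L_k)$. By \eqref{eq:growth}, there are at most $Q^{k+1}$ groups. For each group take
\[ \B_j=\{L_0\cdots L_{j-1}b_\omega:\omega\in W(T_j-T_{j-1}),\ L_\omega=L_j\}. \]
By Section \ref{sec:ssm}, this is a digit system, and each of its points comes from at most $C_\K$ words. Finally, $e^{-sT_k}\leq Qe^{-dT_k}$.
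\end{proof}

\subsection{Equidistribution of relative positions}
For $0<\alpha\leq1/2$ and $j\geq0$, set
\[ \ell_j=2^{-j}\alpha T,\qquad T_j=T-\ell_j,\qquad\delta_j=e^{-\ell_j},\qquad\vp_j=\Phi_{T_j-\ell_j,\,T_j}. \]
Then $\delta_j=\delta_{j+1}^2$ and $\vp_{j+1}=\Phi_{T_j,T_{j+1}}$. Write
\[ h\Phi_{0,T_j}=a_j+r_{T_j}A_j\psi_{B_j},\qquad c_j(b)=\frac{a_j-b}{r_{T_j}}\quad(b\in\B_{\leq j}). \]
The vector $c_j(b)$ is the position of a piece of the chain relative to a piece of $\K$ of comparable size. Recall that $|A_j-I|\leq1/2$ and $|B_j|\leq1/4$.

\begin{proposition}\label{prop:pos}
For every $\kappa>0$ there are $k$ and $\alpha$ with the following property. Let $(\B_j)$ be a digit system for $T_0,\dots,T_k$. Let $E(\vp_k)$ be a family of sets of pairs $(c,A)$, with $|c|\lesssim1$, such that $\Nc_{\delta_k}(E(\vp_k))\lesssim\delta_k^{\kappa-d^2-d}$. Then
\[ \P\big((c_k(b),A_k)\in E(\vp_k)\text{ for some }b\in\B_{\leq k}\big) \]
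is negligible at scale $\delta_k$.
\end{proposition}

\begin{proof}
Let $\kappa_j=(3/4)^j(d^2+d+1)$, and choose $k$ with $\kappa_k\leq\kappa$. Choose $\theta>0$ small in terms of $\kappa_k$ and $d$. Let $m$ be given by Proposition \ref{prop:der}, and take $\alpha=1/(m+1)$. Then $T_j\geq m\ell_j$ for all $j$.

We prove the statement with $(j,\kappa_j)$ in place of $(k,\kappa)$, by induction on $j$. For $j=0$, either all the sets are empty or $1\lesssim\delta_0$, so it holds. Assume it for $j$. Write $\delta=\delta_{j+1}$ and $\vp=\vp_{j+1}$, and let $E(\vp)$ be a family for the index $j+1$.

\smallskip
\emph{Step 1: removing large fibres.} Call a $\delta$-cube of matrices heavy if more than $\delta^{\kappa_{j+1}-d-\theta}$ of the $\delta$-cubes meeting $E(\vp)$ project to it. There are $\lesssim\delta^{\theta-d^2}$ heavy cubes. By Proposition \ref{prop:der}, $A_{j+1}$ lies in one of them with negligible probability. We may therefore assume that there are none.

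\smallskip
\emph{Step 2: going back to time $T_j$.} Suppose that $(c_{j+1}(b+b'),A_{j+1})\in E(\vp)$, with $b\in\B_{\leq j}$ and $b'\in\B_{j+1}$. By \eqref{eq:comp},
\begin{equation}\label{eq:back}
c_j(b)+A_j\psi_{B_j}(a_\vp)=\frac{b'}{r_{T_j}}+r_\vp\,c_{j+1}(b+b'),\qquad A_{j+1}=A_jJ(B_j,a_\vp)A_\vp,
\end{equation}
where $r_\vp\approx\delta$. In particular $|c_j(b)|\lesssim1$, so $(c_j(b),A_j)$ lies in one of $\lesssim\delta^{-d^2-d}$ $\delta$-cubes $q$.

Fix $\vp_j$, $\vp$ and $q$. By (F2), $|B_j-B_{\vp_j}|\lesssim\delta^2$. The first identity in \eqref{eq:back} then confines $b'$ to a ball of radius $\lesssim e^{-T_{j+1}}$, which leaves $\lesssim1$ choices. The second confines $A_{j+1}$ to $\lesssim1$ $\delta$-cubes. By Step 1, $c_{j+1}(b+b')$ lies in one of $\lesssim\delta^{\kappa_{j+1}-d-\theta}$ $\delta$-cubes. Using the first identity again, we obtain sets $F(\vp_j,\vp,q)\subset\R^d$ such that
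\begin{equation}\label{eq:F}
c_j(b)+A_j\psi_{B_{\vp_j}}(a_\vp)\in F(\vp_j,\vp,q),\qquad\Nc_{\delta^2}\big(F(\vp_j,\vp,q)\big)\lesssim\delta^{\kappa_{j+1}-d-\theta}.
\end{equation}

\smallskip
\emph{Step 3: evaluating at $d+1$ points.} Given the chain up to time $T_j$, only $\lesssim1$ points $b\in\B_{\leq j}$ satisfy $|c_j(b)|\lesssim1$. Let $\vp^0,\dots,\vp^d$ be independent copies of $\vp$. By Jensen's inequality, the $(d+1)$-st power of the probability we want to bound is $\lesssim$ the probability that a single such $b$ satisfies \eqref{eq:F} for all of $\vp^0,\dots,\vp^d$.

By (F1), outside an event of negligible probability, each $a_{\vp^i}$ is at distance at least $\delta^\theta$ from the affine span of its predecessors. Fix $\vp^0,\dots,\vp^d$ with this property, and put $Y_i=\psi_{B_{\vp_j}}(a_{\vp^i})$. The determinant of the vectors $(Y_i,1)$ equals that of the vectors $(a_{\vp^i},1)$ divided by $\prod_i(1+B_{\vp_j}\cdot a_{\vp^i})$. Its modulus is therefore $\gtrsim\delta^{d\theta}$. So the linear map
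\[ (c,A)\mapsto(c+AY_0,\dots,c+AY_d) \]
has an inverse of norm $\lesssim\delta^{-d\theta}$.

Taking the union over $q$, we find that $(c_j(b),A_j)$ lies in a set $E'(\vp_j)$ with
\[ \Nc_{\delta^2}(E'(\vp_j))\lesssim\delta^{-d^2-d}\cdot\delta^{(d+1)(\kappa_{j+1}-d)-C\theta},\qquad C=C(d). \]
Since $d\geq2$, we have $(d+1)\kappa_{j+1}\geq\frac94\kappa_j$. If $C\theta\leq\kappa_k/4$, the right side is at most $\delta_j^{\kappa_j-d^2-d}$. The induction hypothesis applies to $E'$ and completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trans}}
Let $\gamma=\min\{1,2\eta_1/(d+2)\}$. Take $k$ and $\alpha$ from Proposition \ref{prop:pos} with $\kappa=\gamma/2$. They depend only on $d$. Put $\delta=\delta_k=e^{-2^{-k}\alpha T}$ and $r=r_{T_k}$. By Lemma \ref{lem:split}, it suffices to show that the expectation in the theorem is negligible when $\mu_1$ is replaced by a measure \eqref{eq:split}.

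Define
\[ f(x)=r^d\big(\mu'*(\chi_T-\chi_{T-1})\big)(rx). \]
This is the convolution of a copy of $\mu$, rescaled by a factor $\approx1$, with a smooth kernel of mean zero at scale $\approx\delta$. It is supported where $|x|\lesssim1$. By \eqref{eq:mu} and the inequality $\delta^{s-d}\leq Q$,
\begin{equation}\label{eq:f}
|f|\lesssim1,\qquad|\nabla f|\lesssim1/\delta,\qquad|\hat f(\xi)|\lesssim\delta|\xi| .
\end{equation}
Let $Z=\Phi_{T_k,2T}(y)$. For $|A-I|\leq1/2$ and $|B|\leq1/4$, put
\[ F(c,A,B)=\E\,f\big(c+A\psi_B(Z)\big). \]
Then $|F|\lesssim1$, $F$ has Lipschitz constant $\lesssim1/\delta$, and $F$ vanishes unless $|c|\lesssim1$. The expectation to be bounded equals
\begin{equation}\label{eq:final}
\E\sum_{b\in\B_{\leq k}}m_br^{-d}F\big(c_k(b),A_k,B_k\big).
\end{equation}
Here $m_br^{-d}\lesssim1$, and the sum has $\lesssim1$ non-zero terms.

By Plancherel's theorem,
\[ \int|F(c,A,B)|^2dc=\int|\hat f(\xi)|^2\,\big|\E\,e\big(A^{\mathsf T}\xi\cdot\psi_B(Z)\big)\big|^2\,d\xi . \]
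We split the integral into three ranges.
\begin{itemize}
\item By \eqref{eq:f}, the range $|\xi|\leq\delta^{-1/(d+2)}$ contributes $\lesssim\delta$.
\item The range $|\xi|\geq\delta^{-2}$ contributes $\lesssim\delta^4\|\nabla f\|_2^2\lesssim\delta^2$.
\item In the remaining range Proposition \ref{prop:four} applies, because $\delta^{-2}\leq e^{2T-T_k}$. This range contributes $\lesssim\delta^{2\eta_1/(d+2)}\|f\|_2^2$.
\end{itemize}
Hence $\int|F(c,A,B)|^2dc\lesssim\delta^\gamma$ for all $A$ and $B$.

Apply Lemma \ref{lem:level} in the variable $v=(c,A)$, letting $B$ range over the vectors allowed by (F2) for the given $\vp_k$. For small $\theta=\theta(d)$, the inequality $|F(c_k(b),A_k,B_k)|\geq\delta^\theta$ forces $(c_k(b),A_k)$ into a set $E(\vp_k)$ with $\Nc_\delta(E(\vp_k))\lesssim\delta^{\gamma/2-d^2-d}$. By Proposition \ref{prop:pos}, the probability that this happens for some $b$ is negligible. Therefore \eqref{eq:final} is negligible. \qed

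\begin{thebibliography}{KKLM}

\bibitem[AG]{AG} G. Aggarwal and A. Ghosh, \emph{On the packing dimension of weighted singular matrices on fractals}, Adv. Math. 493 (2026), 110931.

\bibitem[BKS]{BKS} S. Baker, O. Khalil and T. Sahlsten, \emph{Fourier decay from $L^2$-flattening}, arXiv:2407.16699.

\bibitem[BHZ]{BHZ} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv:2508.09076.

\bibitem[BD]{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017), 744--771.

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math. 171 (2008), 83--121.

\bibitem[BCC]{BCC} Y. Bugeaud, Y. Cheung and N. Chevallier, \emph{Hausdorff dimension and uniform exponents in dimension two}, Math. Proc. Cambridge Philos. Soc. 167 (2019), 249--284.

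\bibitem[BuD]{BuD} Y. Bugeaud and A. Durand, \emph{Metric Diophantine approximation on the middle-third Cantor set}, J. Eur. Math. Soc. 18 (2016), 1233--1272.

\bibitem[Ch]{Ch} Y. Cheung, \emph{Hausdorff dimension of the set of singular pairs}, Ann. of Math. 173 (2011), 127--167.

\bibitem[CC]{CC} Y. Cheung and N. Chevallier, \emph{Hausdorff dimension of singular vectors}, Duke Math. J. 165 (2016), 2273--2329.

\bibitem[Da]{Da} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. 359 (1985), 55--89.

\bibitem[DFSU]{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. 437 (2024), 109435.

\bibitem[He]{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020), 271--317.

\bibitem[HL]{HL} Y. He and L. Liao, \emph{Hausdorff dimension of $\tau$-approximable points on self-similar sets in $\R^d$}, arXiv:2608.15686.

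\bibitem[Hu]{Hu} J. E. Hutchinson, \emph{Fractals and self-similarity}, Indiana Univ. Math. J. 30 (1981), 713--747.

\bibitem[KKLM]{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. A. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017), 253--277.

\bibitem[Ka]{Ka} R. Kaufman, \emph{Continued fractions and Fourier transforms}, Mathematika 27 (1980), 262--267.

\bibitem[Kh]{Kh} O. Khalil, \emph{Singular vectors on fractals and projections of self-similar measures}, Geom. Funct. Anal. 30 (2020), 482--535.

\bibitem[KP]{KP} T. Kim and J. Park, \emph{Weighted singular vectors in common-base self-similar sets}, arXiv:2608.15845.

\bibitem[Li]{Li} J. Li, \emph{Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 1613--1686.

\bibitem[Ma]{Ma} P. Mattila, \emph{Hausdorff dimension and capacities of intersections of sets in $n$-space}, Acta Math. 152 (1984), 77--105.

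\bibitem[Sch]{Sch} J. Schleischitz, \emph{Metric results on inhomogeneously singular vectors}, arXiv:2201.01527.

\bibitem[Yu]{Yu} H. Yu, \emph{Rational points near self-similar sets}, arXiv:2101.05910.

\end{thebibliography}

\end{document}
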